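\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\X}{\mathfrak X}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\rank}{rank}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{remk}[lem]{Remark}
\numberwithin{equation}{section}

\title{Hypoelliptic random walks with arbitrary steps\\ and stability of transitive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

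\begin{document}
\maketitle

\begin{abstract}
Consider the reversible random walk which follows, for a random time of size $h$, one of finitely many divergence free H\"ormander vector fields on a compact manifold. The law of the time may be singular, for instance that of a coin toss. If the flows preserve no nonzero closed $1$-form, we prove a Poincar\'e inequality with an arbitrarily small loss of derivatives, uniform in $h$, and mixing in $h^{-2}$ steps. For coin tossing, the condition is necessary for this inequality. The result comes from a general stability theorem. If a closed group of diffeomorphisms isotopic to the identity has a transitive Lie algebra and preserves no nonzero closed $1$-form, then the closure of every nearby group has a transitive Lie algebra.
\end{abstract}

\tableofcontents

\section{Introduction and Results}\label{sec1}

This paper deals with random walks along H\"ormander vector fields whose steps may take only finitely many values. Such a walk never leaves one orbit of a countable group, and it is not even clear that it is ergodic. We want bounds on its convergence to equilibrium which do not degenerate with the size of the steps. Our main tool is a stability theorem for transitive groups of diffeomorphisms. It shows that the closure of this countable group contains flows in all directions.\\

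Throughout, $M$ is a connected compact smooth manifold without boundary, of dimension $d\geq1$. A set of vector fields \emph{spans} if its values span $T_xM$ at every $x$. Fix a probability $\mu$ on $M$ with smooth positive density, and write $\bar u=\int u\,d\mu$. Let $X_1,\dots,X_p$ be smooth vector fields, divergence free for $\mu$, which generate a spanning Lie algebra. Given a symmetric probability $\nu\neq\delta_0$ on $\R$, the walk with step size $h$ has the Markov operator
\begin{equation}\label{T}
T_h=\frac1p\sum_{j=1}^pT_{j,h},\qquad T_{j,h}f(x)=\int f(e^{thX_j}x)\,d\nu(t).
\end{equation}

When $\nu$ is uniform on $[-1,1]$, Lebeau and Michel \cite{LM} proved that $T_h$ has a spectral gap of order $h^2$, with the corresponding rate in total variation. They start by bounding a power of $T_h$ from below by an absolutely continuous kernel. The discrete time H\"ormander theorem of Rey \cite{Re} also needs noise with an absolutely continuous part. For the coin tossing law $\nu=\frac12(\delta_{-1}+\delta_1)$, all powers of $T_h$ have atomic kernels, and H\"ormander's condition no longer suffices. On the torus with $X_j=\partial_j$ and $h$ rational, every orbit is finite. We shall see that the only obstruction is of this kind. Our hypothesis is
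\begin{equation}\label{C}
\text{if $\omega$ is a closed $1$-form and each $\omega(X_j)$ is constant, then $\omega=0$.}
\end{equation}

A closed form with $\omega(X_j)$ constant is the same as a closed form invariant under the flows. By Chow's theorem, it vanishes everywhere or nowhere. Hence \eqref{C} is automatic when $M$ does not fibre over the circle \cite{Ti}, for instance when $H^1(M,\R)=0$ or $\chi(M)\ne0$. On any $M$, it holds as soon as the brackets of length at least two span the tangent space at one point, since $\omega$ kills them.

\begin{thm}\label{thm1}
Assume \eqref{C}.

i) There exists $h_0>0$, and for every $s>0$ a constant $C_s$, such that for all $h_1,\dots,h_p\in\,]0,h_0]$ and all $u\in L^2(M)$,
\begin{equation}\label{poinc}
\|u-\bar u\|_{H^{-s}}\leq C_s\sum_{j=1}^p\frac1{h_j}\|u\circ e^{h_jX_j}-u\|_{L^2}.
\end{equation}

ii) For every $\nu$ there exists $h_\nu>0$ such that for all $s>0$, $h\in\,]0,h_\nu]$ and $f\in H^s(M)$,
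\begin{equation}\label{mix}
h^2\sum_{n\geq0}\|T_h^nf-\bar f\|_{L^2}^2\leq C_{s,\nu}\|f\|_{H^s}^2 .
\end{equation}
In particular $\|T_h^nf-\bar f\|_{L^2}\leq C(nh^2)^{-1/2}\|f\|_{H^s}$, the eigenvalue $1$ of $T_h$ is simple, and the law of the walk converges weakly to $\mu$ from almost every starting point.

Conversely, if \eqref{C} fails, then for any fixed $h_1,\dots,h_p>0$ the inequality \eqref{poinc} is false as soon as $0<s<1/(p+\dim H^1(M,\R))$.
\end{thm}

The steps $h_j$ are subject to no Diophantine or genericity condition.

\begin{remk}
We do not reach $s=0$, and we do not prove convergence from every starting point. For invariant vector fields on $SU(2)$, \eqref{poinc} with $s=0$ would give a spectral gap for rotations with arbitrary small angles. This is known for algebraic generators \cite{BoGa} and is a well known open problem in general, see \cite{DDZ}. Convergence in total variation is of course false for atomic $\nu$.
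\end{remk}

We now state the stability theorem, in which no volume form is involved. Let $\Diff(M)$ be the group of smooth diffeomorphisms with the $C^\infty$ topology, and $\Diff_0(M)$ its identity component. For a subgroup $\Gamma$ with closure $\overline\Gamma$, set
$$\Lie(\Gamma)=\{v\in C^\infty(M,TM),\ e^{tv}\in\overline\Gamma\text{ for all }t\in\R\}.$$
This is a closed Lie algebra \cite[Proposition B.1]{BGH}, clearly invariant under $\overline\Gamma$. We call $\Gamma$ \emph{ample} if $\Lie(\Gamma)$ spans.

\begin{thm}\label{thm2}
Let $G\subset\Diff_0(M)$ be a closed ample group which preserves no nonzero closed $1$-form. There exist $g_1,\dots,g_q\in G$ and an integer $r$ such that any smooth diffeomorphisms $f_1,\dots,f_q$ sufficiently $C^r$-close to $g_1,\dots,g_q$ generate an ample group $\Gamma$. Moreover:

i) $\Gamma$ is ergodic for the Lebesgue measure class. It has at most one invariant probability, and such a probability has a smooth positive density.

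ii) For every $\eps>0$ there is $C_\eps$ such that, for $\delta\in\,]0,1]$, any point of $M$ is sent within distance $\delta$ of any other by a word of length at most $C_\eps\delta^{-\eps}$ in the $f_a^{\pm1}$.
\end{thm}

So on a manifold which does not fibre over the circle, being ample is an open property of subgroups of $\Diff_0(M)$. The group $G$ may have finite or infinite dimension, and may preserve a metric, a foliation, a symplectic or a contact structure. The $f_a$ need not preserve anything. Call a tuple of diffeomorphisms \emph{stably ample} if all tuples in a $C^\infty$ neighborhood generate ample groups. It is then robustly minimal and stably ergodic.

\begin{cor}\label{cor}
i) If \eqref{C} holds, $(e^{hX_1},\dots,e^{hX_p})$ is stably ample for all small $h>0$. If \eqref{C} fails, then for every $h>0$ it is a limit of tuples having a nonconstant smooth invariant function.

ii) Let a connected Lie group $H$ act smoothly on $M$, with $[H,H]$ transitive. For example, $H$ is perfect and $M$ is any compact homogeneous space of $H$. Then every tuple which generates a dense subgroup of $H$ is stably ample.
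\end{cor}

Let us compare with earlier work. In a perfect Lie group, generating a dense subgroup is an open condition (Kuranishi \cite{Ku}, Breuillard--Gelander \cite{BrGe}), and the Solovay--Kitaev algorithm \cite{DN} is a quantitative form of this fact. There the perturbations stay in the Lie group. Orbits of time $h$ maps were described for a class of nilpotent systems in \cite{BMP}. Iterated commutators of diffeomorphisms near the identity were studied by Ghys \cite{Gh}. Nakai \cite{Na}, Loray--Rebelo \cite{LR} and Belliart \cite{Be} find local flows in the closure of analytic pseudogroups. They renormalize with a contraction, which does not exist when a volume is preserved.

For volume preserving perturbations of dense groups of rotations of $S^d$, ergodicity is due to Dolgopyat--Krikorian \cite{DK} for even $d$, and was recently obtained for all $d\ge2$ by DeWitt--Dolgopyat--Zhang \cite{DDZ}. This statement is contained in the case $H=SO(d+1)$ of corollary \ref{cor}. The general results of \cite{DD,DDZ,BZ} give spectral gaps or equidistribution, and also cover some discrete groups, but they assume expansion or gaps for the derivative cocycle. Theorem \ref{thm2} assumes nothing on this cocycle.\\

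Here is the plan of the paper.

In section \ref{sec2} we let the coin tossing walk act on vector fields. Its limit generator is elliptic but not self-adjoint. From its spectral theory we get proposition \ref{propP}, which expresses finitely many fields of $\Lie(G)$ through their own brackets by means of a finite rank projector.

Section \ref{sec3} collects estimates on products of diffeomorphisms.

Section \ref{sec4} contains the main construction, proposition \ref{propmain}. It is a commutator iteration in the spirit of Solovay--Kitaev. The loss of derivatives is handled by interpolation as in the Nash--Moser method \cite{Ha}, and real coefficients are turned into integers by Maurey's sampling argument \cite{Pi}.

In section \ref{sec5} we prove the results stated above. The appendix contains a smoothing lemma and two quoted theorems.

\section{The lifted walk on vector fields}\label{sec2}

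Fix a Riemannian metric on $M$. Let $\X$ be the Fr\'echet space of smooth real vector fields. We write $\|\cdot\|_r$ for the $C^r$ norm, and $\|\cdot\|_{r\to r'}$ for the norm of an operator from $C^r$ to $C^{r'}$. A diffeomorphism $g$ acts on vector fields by the push-forward $g_*$, and we set
$$D_vu=\frac d{dt}\Big|_{t=0}(e^{tv})_*u=-[v,u].$$
For $Y=(y_1,\dots,y_m)\in\X^m$ and $\tau>0$, let
\begin{equation}\label{S}
S_{Y,\tau}=\int_{\R^m}\chi(t)\,\big(e^{\tau t_1y_1}\cdots e^{\tau t_my_m}\big)_*\,dt,
\end{equation}
where $\chi\geq0$ is a fixed smooth function with integral $1$, supported in the unit ball. If $Y$ spans and $\tau$ is small, this operator has a smooth kernel (lemma \ref{lemS}). For $u\in\X$ one has $S_{Y,\tau}u\to u$ in $\X$ as $\tau\to0$.

Until the end of section \ref{sec4}, $G$ is as in theorem \ref{thm2} and $\g=\Lie(G)$. A \emph{module} is a closed $G$-invariant linear subspace $\n\subset\X$. It satisfies $[\g,\n]\subset\n$.

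Let $\mathcal H$ be the Hilbert space of complex $L^2$ vector fields, and let $\W$ be the weak-$*$ closure in $\mathcal L(\mathcal H)$ of the span of the $g_*$, $g\in G$. It is an algebra, and it preserves every closed $G$-invariant subspace of $\mathcal H$. Let $\A$ be the algebra of real operators in $\W$ with finite rank and smooth kernel. Matrices in $M_m(\A)$ act on $m$-tuples of vector fields, on which $D_v$ acts componentwise.

\begin{prop}\label{propP}
There exists $V=(v_1,\dots,v_m)\in\g^m$ such that the $v_i$ span, the $[v_i,v_{i'}]$ span, and the following holds. For some $P\in M_m(\A)$, finitely many $A_j,B_j\in M_m(\A)$ and indices $i(j)$,
\begin{equation}\label{P}
P^2=P,\qquad PV=V,\qquad P=\sum_jA_jD_{v_{i(j)}}B_j .
\end{equation}
\end{prop}

We need two lemmas. To a finite spanning family $Y=(y_1,\dots,y_n)$ in $\g$ we attach the operator $\Delta_Y=-\sum_iD_{y_i}^2$ on $\mathcal H$, with domain $H^2$.

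\begin{lem}\label{lemspec}
The spectrum of $\Delta_Y$ is discrete. For $R\geq0$, let $\Pi_R$ be the Riesz projector associated with the eigenvalues of modulus at most $R$.

i) $\Pi_R\in\A$.

ii) For every module $\n$, the spaces $\Pi_R\n$ lie in $\n$ and their union is dense in $\n$.

iii) If $\n\subset\n'$ are modules and $\Delta_Y^l\n'\subset\n$ for some $l$, then $\dim\n'/\n\leq\rank\Pi_0$.
\end{lem}

\begin{proof}
Write $\Delta=\Delta_Y$. Since $D_y+D_y^*$ has order $0$, $\Delta$ differs by a first order operator $B$ from the elliptic self-adjoint operator $\Delta'=\sum D_{y_i}^*D_{y_i}\geq0$. On any ray from $0$ other than $\R_+$ we have $\|B(\Delta'-\lambda)^{-1}\|=O(|\lambda|^{-1/2})$, hence
\begin{equation}\label{ray}
\|(\Delta-\lambda)^{-1}\|=O(|\lambda|^{-1}),\qquad|\lambda|\to\infty .
\end{equation}
The resolvent maps $\mathcal H$ to $H^2$, so it lies in a Schatten class and the spectrum is discrete. The projector $\Pi_R$ is real and has finite rank. Its kernel is smooth, by elliptic regularity for $\Delta$ and $\Delta^*$.

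To see that $\Pi_R\in\W$, consider the coin tossing operator
$$F(t)=\frac1{2n}\sum_{i=1}^n\sum_\pm\big(e^{\pm\sqrt{2nt}\,y_i}\big)_* .$$
For smooth $u$, $(F(t)u-u)/t\to-\Delta u$. If $U_s=(e^{sy_i})_*$, then $U_s^*U_s$ is a field of endomorphisms which depends smoothly on $s$ and equals $1$ at $s=0$. So for small $s$,
$$\|\tfrac12(U_s+U_{-s})u\|^2\leq\tfrac12\big(\|U_su\|^2+\|U_{-s}u\|^2\big)\leq(1+Cs^2)\|u\|^2 .$$
Together with $\|U_s\|\le e^{C|s|}$, this gives $\|F(t)\|\leq e^{Ct}$. By theorem \ref{chernoff}, $e^{-t\Delta}$ is the strong limit of $F(t/l)^l$, and so it lies in $\W$. By the Laplace transform, $(\Delta-\lambda)^{-1}\in\W$ when $\operatorname{Re}\lambda$ is very negative. By analytic continuation this holds on the whole resolvent set, and i) follows.

Let $\mathcal N$ be the closure of $\n+i\n$ in $\mathcal H$. The operator $S_{Y,\tau}$ preserves $\n$ and is continuous from $L^2$ to $C^\infty$, so it maps $\mathcal N$ into $\n+i\n$. Letting $\tau\to0$ we get $\mathcal N\cap\X=\n$. Since $\W$ preserves $\mathcal N$, this gives $\Pi_R\n\subset\n$.

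The resolvent also preserves $\mathcal N$. By \eqref{ray}, theorem \ref{keldysh} applies to the restriction of $\Delta$ to $\mathcal N$. Thus $\bigcup_R\Pi_R\n$ is dense in $\n$ for the $L^2$ norm. Given $u\in\n$, approximate $(\Delta-\lambda)^lu$ in this way, with $\lambda$ real and very negative, and apply $(\Delta-\lambda)^{-l}$. This gives density for the $H^{2l}$ norm, for every $l$, and proves ii).

Finally, $\Delta$ is invertible on the finite dimensional space $(\Pi_R-\Pi_0)\n'$, which therefore lies in $\n$. By ii), the closed subspace $\n+\Pi_0\n'$ equals $\n'$. This proves iii).
\end{proof}

The next lemma is the only place where the hypothesis on closed forms is used. For Lie algebras of formal vector fields, a chain condition of this type is due to Guillemin \cite{Gu}.

\begin{lem}\label{lemperf}
There is a spanning module $\h\subset\g$ such that $[\h,\h]$ is dense in $\h$.
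\end{lem}

\begin{proof}
Let $\h_0=\g$, and let $\h_{j+1}$ be the closure of $[\h_j,\h_j]$. This is a decreasing sequence of modules. We first show that they all span.

Suppose that $\h_j$ spans, and that $\xi\in T^*_{x_0}M\setminus\{0\}$ kills the values of $\h_{j+1}$ at $x_0$. For $v\in\h_j$ put $\phi(v)=\langle\xi,v(x_0)\rangle$. If $w\in\h_j$, then
$$\frac d{dt}\phi\big((e^{tw})_*v\big)=\phi\big(D_w(e^{tw})_*v\big)=0 .$$
So $\phi$ is invariant under the group generated by the flows of $\h_j$. This group has open orbits, hence is transitive. It follows that for every $x$, $\phi(v)$ depends only on $v(x)$. As $\h_j$ spans, there is a unique $1$-form $\omega$ with $\omega(v)\equiv\phi(v)$ for all $v\in\h_j$. It is smooth and nonzero. It is closed, because $d\omega(v,w)=-\phi([v,w])=0$.

Let $\Omega$ be the space of closed forms $\alpha$ such that $\alpha(v)$ is constant for each $v\in\h_j$. It is $G$-invariant. An exact form in $\Omega$ vanishes at some point, so all these constants vanish and the form is zero. For $g\in G$, the form $g^*\omega-\omega\in\Omega$ is exact, since $g$ is isotopic to the identity. Thus $\omega$ is $G$-invariant, a contradiction.

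Now apply lemma \ref{lemspec} iii) with $Y\subset\h_j$. Since $\Delta_Y\h_j\subset\h_{j+1}$, the quotient $\h_j/\h_{j+1}$ has finite dimension. Hence $\g/\h_j$ is a finite dimensional solvable Lie algebra. Fix a spanning family $Y\subset[\g,\g]$, independent of $j$. By Lie's theorem, the $D_{y_i}$ are strictly triangular in a common basis of the complexification of $\g/\h_j$. So a power of $\Delta_Y$ maps $\g$ into $\h_j$, and $\dim\g/\h_j\leq\rank\Pi_0$ for all $j$. The sequence $\h_j$ is therefore eventually constant, and we let $\h$ be its last term.
\end{proof}

\begin{proof}[Proof of proposition \ref{propP}]
Fix one operator $\Delta_Y$. By lemma \ref{lemspec} ii) and compactness, both $\Pi_R\h$ and $[\Pi_R\h,\Pi_R\h]$ span when $R$ is large. Let $\n_R\subset\h$ be the module generated by $\Pi_R\h$. For a spanning family $Y'\subset\n_R$ we have $\Delta_{Y'}\h\subset\n_R$, so $\n_R$ has finite codimension in $\h$. The $\n_R$ increase and have dense union. Hence we can fix $R$ with $\n_R=\h$.

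Put $\Pi=\Pi_R$, and let $V$ be a basis of $\Pi\h$. The linear span of the $g_*v_i$ is dense in $\h$. By lemma \ref{lemperf}, so is the linear span of the $g_*D_{v_i}g'_*v_{i'}$, with $g,g'\in G$. Since $\Pi\h$ has finite dimension, each $v_l$ is then a finite linear combination of fields
$$(\Pi g_*)\,D_{v_i}\,(g'_*\Pi)\,v_{i'} .$$
In other words $EV=V$, where $E$ is a finite sum of terms $AD_{v_i}B$ with $A,B\in M_m(\A)$. Such a term is the norm limit of $t^{-1}A((e^{tv_i})_*-1)B$, so $E\in M_m(\A)$.

Let $P$ be the Riesz projector of $E$ at the eigenvalue $1$. Since $E$ has finite rank, $P$ is a real polynomial in $E$ without constant term. This gives \eqref{P}.
\end{proof}

We shall use the definition of $\A$ only through the following approximation by finitely many group elements.

\begin{lem}\label{lemapprox}
Let $A\in\A$ and $\eta>0$. For every small $\tau$ there is a finite real linear combination $a$ of operators $g_*$, $g\in G$, such that $\|A-S_{V,\tau}\,a\,S_{V,\tau}\|_{1\to2}\leq\eta$.
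\end{lem}

\begin{proof}
Write $S=S_{V,\tau}$. We have $SAS-A=SA(S-1)+(S-1)A$. Both terms tend to $0$ with $\tau$ in the norm $\|\cdot\|_{1\to2}$. For the first this is because $\|S-1\|_{1\to0}\leq C\tau$, and for the second because $A$ has finite rank.

Now fix $\tau$ and $l>2+d/2$. The map $W\mapsto SWS$ sends $\mathcal L(\mathcal H)$ into the Hilbert space of Hilbert--Schmidt operators from $\mathcal H$ to $H^l$. It is continuous from the weak-$*$ to the weak topology, since $\langle SWS,T\rangle=\operatorname{tr}(ST^*SW)$ and $ST^*S$ is of trace class. A linear subspace has the same weak and norm closures. So $SAS$ is a Hilbert--Schmidt limit of operators $SaS$. We conclude by taking real parts and using $H^l\subset C^2$.
\end{proof}

\section{Rough bounds on products}\label{sec3}

Embed $M$ in a Euclidean space, so that $\|g\|_r$ makes sense for a diffeomorphism $g$. Put $(\Exp v)(x)=\exp_x(v(x))$. The map $\Exp$ sends a small $C^1$ ball of vector fields bijectively onto a $C^1$ neighborhood $\mathcal U$ of the identity, and we call its inverse $\Log$.

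A \emph{path} for $g$ is a piecewise smooth isotopy from the identity to $g$. If it is generated by the time dependent field $\zeta_t$, we put
$$|g|_r=\int\|\zeta_t\|_r\,dt .$$
This depends on the path, which will be clear from the context. Products carry the concatenated path and inverses the reversed one, so $|gg'|_r=|g|_r+|g'|_r$ and $|g^{-1}|_r=|g|_r$. The \emph{straight path} of $g\in\mathcal U$ is $t\mapsto\Exp(t\Log g)$.

The point of the following standard lemma is that its bounds are linear in the highest norm.

\begin{lem}\label{lemtame}
Let $r\geq1$.

i) $\|g\|_r\leq C_re^{C_r|g|_1}(1+|g|_r)$. If $g\in\mathcal U$, the same bound holds for $\|\Log g\|_r$.

ii) The straight path of $g\in\mathcal U$ satisfies $|g|_r\leq C_r\|\Log g\|_r$.
\end{lem}

\begin{proof}
Extend $\zeta_t$ to the ambient space by a fixed linear extension operator, and let $g_t$ be its flow. Let $a_r(t)$ be the supremum of the derivatives of $g_t$ of orders $1$ to $r$. Gronwall's lemma gives $a_1\leq L:=Ce^{C|g|_1}$.

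For $r\geq2$, $\partial_tD^rg_t$ is the sum of $D\zeta_t\cdot D^rg_t$ and of terms $D^j\zeta_t(D^{r_1}g_t,\dots,D^{r_j}g_t)$ with $j\geq2$ and $\sum r_i=r$. Interpolate each factor between the orders $1$ and $r$, and use Young's inequality. Such a term is then at most
$$C_rL^{C_r}\big(\|\zeta_t\|_1a_r\big)^{\frac{r-j}{r-1}}\|\zeta_t\|_r^{\frac{j-1}{r-1}}\leq\|\zeta_t\|_1a_r+C'_rL^{C'_r}\|\zeta_t\|_r .$$
A second use of Gronwall's lemma gives the bound on $\|g\|_r$.

The other assertions follow from the usual tame estimates for composition and inversion \cite[II.2]{Ha}. For ii), the straight path has $\|\partial_tg_t\|_r\leq C_r\|\Log g\|_r$ and $\|g_t^{-1}\|_r\leq C_r(1+\|\Log g\|_r)$. One then applies $\|a\circ\psi\|_r\leq C_r(\|a\|_r+\|a\|_1\|\psi\|_r)$, valid for $\|\psi\|_1\leq C$, to $\zeta_t=\partial_tg_t\circ g_t^{-1}$.
\end{proof}

Everywhere else, polynomial bounds are enough. In the next lemma, $\Lambda_r\geq2$ is a nondecreasing sequence which bounds the $C^r$ norms of $u$, $v$, $u_j$ and $g^{\pm1}$. The symbol $O(t)$ denotes a quantity whose $C^r$ norm is at most $C_r\Lambda_{r+c}^{C_r}\,t$ for every $r$, where $c$ is an absolute integer. The positive numbers $s,t,Nt,\delta$ are assumed smaller than a fixed negative power of $\Lambda_c$. For diffeomorphisms, $[a,b]=aba^{-1}b^{-1}$.

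\begin{lem}\label{lemtaylor}
One has
\begin{align}
\Log\big(g\Exp(tv)g^{-1}\big)&=t\,g_*v+O(t^2),\label{conj}\\
\Log\big[\Exp(su),\Exp(tv)\big]&=st\,D_uv+O(st(s+t)),\label{comm}\\
\Log\big(\Exp(tu_1)\cdots\Exp(tu_N)\big)&=t\textstyle\sum_ju_j+O(N^2t^2).\label{prod}
\end{align}
If moreover $\|v\|_1\leq C$ and $\gamma=\Exp(\delta v+\delta^2u)$, then for $|\theta|\leq1$,
\begin{equation}\label{euler}
\gamma^{\lfloor\theta/\delta\rfloor}=e^{\theta v}+O(\delta),\qquad
\big\|(\gamma^{\lfloor\theta/\delta\rfloor})_*-(e^{\theta v})_*\big\|_{r+1\to r}\leq C_r\Lambda_{r+c}^{C_r}\,\delta .
\end{equation}
\end{lem}

\begin{proof}
The first two formulas are Taylor expansions in the parameters. The left side of \eqref{comm} vanishes when $st=0$, and its mixed derivative at the origin is $D_uv$.

For \eqref{prod}, concatenate the straight paths, each run in time $t$. On the $j$-th piece the generating field is $\zeta_\sigma=u_j+O(t)$. By lemma \ref{lemtame} the isotopy $g_\sigma$ is $O(1)$. The equation $\partial_\sigma g_\sigma=\zeta_\sigma\circ g_\sigma$ gives first $g_\sigma=\mathrm{id}+O(Nt)$, and then $g_{Nt}=\mathrm{id}+\int\zeta_\sigma\,d\sigma+O(N^2t^2)$.

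For \eqref{euler}, note that $\gamma^{\pm1}=e^{\pm\delta v}+O(\delta^2)$. By lemma \ref{lemtame}, $\gamma^j$ and $e^{j\delta v}$ are $O(1)$ for $|j|\delta\leq2$. Replacing the factors one at a time gives the first estimate. The same estimate holds for the inverse maps, and the operator bound follows from the mean value theorem.
\end{proof}

\section{Small elements of the perturbed group}\label{sec4}

Let $V$ be given by proposition \ref{propP}, and put
$$\delta_k=2^{-(3/2)^k},\qquad\text{so that }\delta_{k+1}=\delta_k^{3/2}.$$
Let $\rho_0>0$ be so small that lemma \ref{lemS} applies, and that every tuple $Y$ with $\|Y-V\|_2\leq\rho_0$ has the two spanning properties of $V$.

\begin{prop}\label{propmain}
There exist $(g_1,\dots,g_q)\in G^q$, integers $r_*$ and $k_0$, and a $C^{r_*}$-open neighborhood $U$ of this tuple in $\Diff(M)^q$ with the following property. For $f=(f_1,\dots,f_q)\in U$ and $k\geq k_0$, there are words $\gamma_{k,1},\dots,\gamma_{k,m}\in\mathcal U$ in the $f_a^{\pm1}$, of length at most $C\delta_k^{-5}$, such that the tuples
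$$V_k=(v_{k,1},\dots,v_{k,m}),\qquad v_{k,i}=\delta_k^{-1}\Log\gamma_{k,i},$$
converge in $\X^m$ and satisfy
$$\|V_k-V\|_2\leq\rho_0,\qquad\|V_k\|_r\leq C_r\quad\text{for all }r.$$
The constants are independent of $k$, and uniform for $f$ in a compact subset of $U$.
\end{prop}

Commutators easily give small elements. The difficulty is to keep control of their directions $V_k$, since a direct iteration could multiply the error by a constant at each stage. We avoid this in two ways. First, $V_{k+1}$ is obtained from $V_k$ by applying an approximate \emph{projector}, which \eqref{P} allows us to write with commutators. Second, the smoothing operator used to build this projector is not recomputed from $V_k$. It is only refined at ever smaller scales, so that it converges whatever the $V_k$ are.\\

{\bf Step 1: Choice of the generators.}\\

In this section, $\|\cdot\|$ is the norm of operators on $m$-tuples of $C^2$ vector fields. We have $\|D_y\|_{2\to1}\leq C\|y\|_2$. By \eqref{P}, we can choose $\rho\in\,]0,\rho_0]$, and then $\eta>0$, with the following property.

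Suppose that $\|Y-V\|_2\leq\rho$, and that $Q,A'_j,B'_j$ are within $2\eta$ of $P,A_j,B_j$ in the norm $\|\cdot\|_{1\to2}$. Then the spectrum of $Q$ lies in the two discs $|z|<1/20$ and $|z-1|<1/20$, and its resolvent is bounded by a fixed constant on their boundaries. The Riesz projector $P'$ of $Q$ for the second disc satisfies
\begin{equation}\label{choice}
\|P'V-V\|_2\leq\rho/2,\qquad\Big\|P'-\sum_jA'_jD_{y_{i(j)}}B'_j\Big\|\leq1/4 .
\end{equation}

By lemma \ref{lemapprox}, fix $\tau\le1$ and $K=S_{V,\tau}$ such that $P,A_j,B_j$ are within $\eta$ of matrices whose entries have the form $KaK$. Let $g_{m+1},\dots,g_q$ be the elements of $G$ which occur in the combinations $a$, and fix a path for each.

Let $k_0$ be a large integer, and put $g_i=e^{\delta_{k_0}v_i}$ for $i\leq m$. We write nearby diffeomorphisms as
$$f_i=\Exp(\delta_{k_0}v_i+\delta_{k_0}^2z_i)\quad(i\leq m),\qquad f_a=\Exp(\delta_{k_0}z_a)\,g_a\quad(a>m),$$
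and call $\Gamma$ the group they generate. For the tuple $(g_1,\dots,g_q)$ itself, the fields $z=(z_1,\dots,z_q)$ are bounded in each $C^r$ independently of $k_0$.

From now on, a \emph{constant} may depend on the objects chosen before $k_0$, and on an upper bound for finitely many norms $\|z\|_r$. It never depends on $k$ or $k_0$. We shall impose finitely many conditions of the form ``$k_0$ is larger than a constant''. Together they involve a single norm $\|z\|_{r_*}$. We fix a bound for this norm which holds strictly for $(g_1,\dots,g_q)$, then we fix $k_0$, and the bound defines $U$. On a compact subset of $U$ all the $\|z\|_r$ are bounded, which gives the uniformity.\\

{\bf Step 2: The induction hypothesis.}\\

We start with $\gamma_{k_0,i}=f_i$, so that $v_{k_0,i}=v_i+\delta_{k_0}z_i$. Suppose the words are built up to stage $k$. Let $\ell(k)$ be the largest length of a word $\gamma_{l,i}$ with $l\leq k$, and let $b_r(k)=\max(1,\|V_{k_0}\|_r,\dots,\|V_k\|_r)$. We assume
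\begin{equation}\label{I1}
\|V_l-V\|_2\leq\rho\qquad(k_0\leq l\leq k),
\end{equation}
and, for $k_0\leq l<k$ and $r\geq1$,
\begin{equation}\label{I2}
b_r(l+1)\leq e^{c_rl^2}\delta_l^{-2}b_r(l),\qquad\ell(l+1)\leq e^{c_0l^2}\delta_l^{-2}\ell(l).
\end{equation}
The constants $c_r$ are specified in step 6. Since $\prod_{l<k}\delta_l^{-2}\leq\delta_k^{-4}$, we get
\begin{equation}\label{high}
b_r(k)\leq C_r\delta_k^{-5},\qquad\ell(k)\leq C\delta_k^{-5}.
\end{equation}

Put $\delta=\delta_k$. We write $a\lesssim b$ if for each $\eps>0$ there is a constant $C_\eps$ with $a\leq C_\eps\delta^{-\eps}b$. For instance $e^{Ck^2}\lesssim1$. The exponent in \eqref{high} does not depend on $r$. Interpolation with \eqref{I1} therefore gives
\begin{equation}\label{moderate}
b_r(k)\lesssim1\qquad\text{for every }r.
\end{equation}
We shall apply lemma \ref{lemtaylor} with $\Lambda_r\lesssim1$. So in the rest of this section, $O(t)$ denotes a field with $\|\cdot\|_r\lesssim t$ for every $r$.

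The $\gamma_{l,i}$ always carry their straight paths. We call $g\in\Gamma$ \emph{admissible} if
\begin{equation}\label{adm}
|g|_1\leq Ck^2,\qquad|g|_r\leq C_rk^2b_r(k),\qquad\operatorname{length}(g)\leq Ck^3\delta^{-1}\ell(k),
\end{equation}
with constants which do not involve the $c_r$. By lemma \ref{lemtame} and \eqref{moderate}, such an element satisfies $\|g^{\pm1}\|_r\lesssim1$ and $\|g_*\|_{r\to r}\lesssim1$.\\

{\bf Step 3: A convergent sequence of smoothing operators.}\\

For $\theta\in\,]0,1]$, the discrete version of \eqref{S} is the finite average
$$\sigma_k(\theta)=\int\chi(t)\Big(\gamma_{k,1}^{\lfloor\theta t_1/\delta_k\rfloor}\cdots\gamma_{k,m}^{\lfloor\theta t_m/\delta_k\rfloor}\Big)_*dt .$$
Set $S_k=S_{V_k,2^{-k}}$ and
$$J_{k_0}=\sigma_{k_0}(\tau),\qquad J_{k+1}=J_k\,\sigma_k(2^{-k}),\qquad K_k=J_kS_k,\qquad K_{k_0-1}=K .$$
By lemma \ref{lemtame} ii) and the convergence of $\sum2^{-l}$, $J_{k+1}$ is an average of operators $g_*$ with $g\in\Gamma$ and
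\begin{equation}\label{supp}
|g|_1\leq C,\qquad|g|_r\leq C_rb_r(k),\qquad\operatorname{length}(g)\leq Ck\delta^{-1}\ell(k).
\end{equation}
The operator $K_k$ is an average over diffeomorphisms which satisfy the first two of these bounds. From \eqref{euler} we obtain
\begin{equation}\label{JK}
\|J_{k+1}-K_k\|_{r+1\to r}\lesssim\delta .
\end{equation}

The same estimate at the previous stage gives $\|J_k-K_{k-1}\|_{r+1\to r}\lesssim\delta^{2/3}$. For $k=k_0$ this comes from \eqref{euler} with $u=z_i$. By lemma \ref{lemS}, $\|S_k\|_{0\to r+1}\lesssim1$. Hence
$$\|K_k-K_{k-1}S_k\|_{0\to r}\leq C_r\delta^{1/2}.$$
The same lemma gives $\|S_k\|_{0\to0}\leq1+C2^{-k}$ and $\|S_k-1\|_{1\to0}\leq C2^{-k}$. In particular $\|K_k\|_{0\to r}\leq(1+C2^{-k})\|K_{k-1}\|_{0\to r}+C_r\delta_k^{1/2}$, and likewise at the earlier stages. We conclude that
\begin{equation}\label{K}
\|K_k\|_{0\to r}\leq C_r,\qquad\|K_k-K_{k-1}\|_{1\to r}\leq C_r2^{-k}.
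\end{equation}

\medskip
{\bf Step 4: A projector made of brackets.}\\

In the matrices of step 1 which approximate $P,A_j,B_j$, replace $K$ by $K_k$ and each $g_a$ by $f_a$. Call the results $Q_k,A_{j,k},B_{j,k}$. Their norms $\|\cdot\|_{0\to r}$ are bounded by constants. We have $\|K_k-K\|_{1\to2}\leq C2^{-k_0}$ and $\|(f_a)_*-(g_a)_*\|_{1\to0}\leq C\delta_{k_0}$. So for $k_0$ large, these matrices are within $2\eta$ of $P,A_j,B_j$.

Let $P_k$ be the Riesz projector of $Q_k$ for the disc around $1$, and put
$$Z_k=\sum_jA_{j,k}D_{v_{k,i(j)}}B_{j,k}.$$
By \eqref{choice} and \eqref{K},
\begin{equation}\label{Pk}
\|P_k-Z_k\|\leq1/4,\qquad\|P_k-P_{k-1}\|\leq C2^{-k}\quad\text{if }k>k_0.
\end{equation}
Since $P_k^2=P_k$, we have $(1-(P_k-Z_k))P_k=Z_kP_k$. This yields the exact identity
\begin{equation}\label{key}
P_k=P_k\sum_{j\geq0}(P_k-Z_k)^jZ_kP_k .
\end{equation}

We now approximate its right side by a polynomial of controlled degree. Let
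$$p_k(z)=\sum_{j=k}^{2k-1}\binom{2k-1}jz^j(1-z)^{2k-1-j}.$$
Then $p_k(1-z)=1-p_k(z)$, and $|p_k(z)|\leq4^k(21/400)^k\leq4^{-k}$ for $|z|\leq1/20$. Put $\widetilde P_k=p_k(Q_k)$. Cauchy's formula, applied to $p_k(z)$ and to $p_k(z)/z$, gives
$$\|\widetilde P_k-P_k\|\leq C4^{-k},\qquad\|\widetilde P_k\|_{2\to r}\leq C\|Q_k\|_{2\to r}\le C_r .$$
Let $\widetilde Z_k$ be obtained from $Z_k$ by replacing each $D_{v_{k,i}}$ with
$$2^k\big((\beta_i)_*-1\big),\qquad\beta_i=\gamma_{k,i}^{\lfloor2^{-k}/\delta\rfloor}.$$
By Taylor's formula and \eqref{euler}, this replacement makes an error at most $C2^{-k}$ in the norm $\|\cdot\|_{2\to0}$. So $\|\widetilde Z_k-Z_k\|\leq C2^{-k}$, and $\|\widetilde P_k-\widetilde Z_k\|\leq1/2$ for $k_0$ large. We define
$$R_k=\widetilde P_k\sum_{j=0}^{k-1}(\widetilde P_k-\widetilde Z_k)^jZ_k\widetilde P_k .$$
Comparison with \eqref{key} gives
\begin{equation}\label{R}
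\|R_k-P_k\|\leq C2^{-k},\qquad\|R_k\|_{2\to r}\leq C_r .
\end{equation}

\medskip
{\bf Step 5: From brackets to commutators.}\\

Expand $R_k$. Each entry is a linear combination of monomials of degree at most $Ck^2$ in the letters $K_k$, $(f_a)_*$, $(\beta_i)_*$ and $D_{v_{k,i}}$. The absolute values of the coefficients add up to at most $e^{Ck^2}$, and each monomial contains exactly one letter $D$.

Replace the letters $K_k$ by $J_{k+1}$, one at a time. By \eqref{supp}, a block of consecutive letters without $D$ is an average of operators $g_*$ where $g$ satisfies the first two bounds of \eqref{adm}. Its norm on every $C^r$ is therefore $\lesssim1$. By \eqref{JK} and \eqref{moderate}, all these replacements together change $R_kV_k$ by $O(\delta)$. Since $g_*D_uv=D_{g_*u}g_*v$, the $l$-th component takes the form
\begin{equation}\label{sum}
(R_kV_k)_l=\sum_\alpha w_\alpha u_\alpha+O(\delta),\qquad u_\alpha=D_{(g_\alpha)_*v_{k,i_\alpha}}\,(g'_\alpha)_*v_{k,j_\alpha}.
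\end{equation}
Here the sum is finite, $\sum|w_\alpha|\leq e^{Ck^2}$, and $g_\alpha,g'_\alpha\in\Gamma$ are admissible. In particular $u_\alpha=O(1)$.

By antisymmetry of the bracket we may assume $w_\alpha\geq0$. By adding a multiple of $D_{v_{k,1}}v_{k,1}=0$, we may also assume
$$\sum w_\alpha=N\delta^{1/2}\quad\text{for an integer }1\le N\leq e^{Ck^2}\delta^{-1/2}.$$
Draw independent indices $\alpha_1,\dots,\alpha_N$, with probabilities proportional to $w_\alpha$. The random field $\delta^{1/2}\sum_nu_{\alpha_n}$ has mean $\sum w_\alpha u_\alpha$. In a fixed Sobolev space contained in $C^2$, its variance is $\lesssim\delta N\lesssim\delta^{1/2}$. So the indices can be chosen such that
\begin{equation}\label{maurey}
\Big\|\delta^{1/2}\sum_{n=1}^Nu_{\alpha_n}-\sum_\alpha w_\alpha u_\alpha\Big\|_2\lesssim\delta^{1/4}.
\end{equation}

We now define
$$\kappa_\alpha=\big[g_\alpha\gamma_{k,i_\alpha}g_\alpha^{-1},\ g'_\alpha\gamma_{k,j_\alpha}(g'_\alpha)^{-1}\big],\qquad\gamma_{k+1,l}=\kappa_{\alpha_1}\cdots\kappa_{\alpha_N}.$$
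For $k_0$ large, lemma \ref{lemtaylor} applies and these elements lie in $\mathcal U$. By \eqref{conj} and \eqref{comm}, $\Log\kappa_\alpha=\delta^2u_\alpha+O(\delta^3)$. By \eqref{prod},
$$\Log\gamma_{k+1,l}=\delta^2\sum_nu_{\alpha_n}+O(N\delta^3+N^2\delta^4)=\delta^{3/2}\Big(\delta^{1/2}\sum_nu_{\alpha_n}+O(\delta)\Big).$$
Since $\delta^{3/2}=\delta_{k+1}$, we get from \eqref{sum} and \eqref{maurey} that
$$V_{k+1}=R_kV_k+e_k,\qquad e_k=O(1),\qquad\|e_k\|_2\lesssim\delta^{1/4}.$$
By interpolation, $\|e_k\|_r\lesssim\delta^{1/8}$ for every $r$. With \eqref{R}, this gives
\begin{equation}\label{next}
\|V_{k+1}-P_kV_k\|_2\leq C2^{-k},\qquad\|V_{k+1}\|_r\leq C_r .
\end{equation}

\medskip
{\bf Step 6: Closing the induction.}\\

We first check \eqref{I2} for $l=k$. The constants in \eqref{next} depend on the $c_r$, so we cannot use that estimate here. The element $\kappa_\alpha$ is admissible, and lemma \ref{lemtame} i) gives
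$$\|\Log\kappa_\alpha\|_r\leq e^{C_rk^2}b_r(k).$$
Now give each $\kappa_\alpha$ its straight path. The resulting path for $\gamma_{k+1,l}$ has $|\cdot|_1\lesssim N\delta^2$, which is at most $1$ for $k_0$ large. It has $|\cdot|_r\leq Ne^{C_rk^2}b_r(k)$. Applying lemma \ref{lemtame} i) again,
$$\|V_{k+1}\|_r\leq\delta^{-3/2}Ne^{C_rk^2}b_r(k)\leq\delta^{-2}e^{C'_rk^2}b_r(k).$$
In the same way, \eqref{adm} gives $\ell(k+1)\leq CNk^3\delta^{-1}\ell(k)\leq\delta^{-2}e^{C'_0k^2}\ell(k)$. The constants $C'_r$ come only from \eqref{adm}, the bound on $N$ and lemma \ref{lemtame}. They do not involve the $c_r$, so we may take $c_r=C'_r$.

We next check \eqref{I1}. For $k>k_0$,
$$P_kV_k-V_k=(P_k-P_{k-1})V_k+(P_{k-1}-1)(V_k-P_{k-1}V_{k-1}).$$
By \eqref{Pk}, and by \eqref{next} at the stages $k-1$ and $k$,
\begin{equation}\label{cauchy}
\|V_{k+1}-V_k\|_2\leq C2^{-k}\qquad(k>k_0).
\end{equation}
At the first stage, \eqref{choice} and \eqref{next} give $\|V_{k_0+1}-V\|_2\leq\rho/2+C2^{-k_0}$. Summing, we get $\|V_{k+1}-V\|_2\leq\rho/2+C2^{-k_0}$, which is at most $\rho$ for $k_0$ large.

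The construction therefore continues for all $k$. By \eqref{next}, the $V_k$ are bounded in every $C^r$. By \eqref{cauchy} and interpolation, they converge in every $C^r$. The bound on the lengths is \eqref{high}. This proves proposition \ref{propmain}.\hfill$\square$

\section{Proof of theorems \ref{thm1} and \ref{thm2}}\label{sec5}

The words of proposition \ref{propmain} have polynomial length. We first shorten them.

\begin{lem}\label{lemshort}
Let $f$ range over a compact subset of $U$, and let $\eps>0$. For every small $\delta$, there is a bounded number of words $\kappa_i$ in the $f_a^{\pm1}$, of length at most $C\delta^{-\eps}$, such that the fields $y_i=\delta^{-1}\Log\kappa_i$ satisfy
$$\|y_i\|_r\leq C_r,\qquad\sum_i\langle\xi,y_i(x)\rangle^2\geq|\xi|^2/C\quad\text{for all }(x,\xi)\in T^*M .$$
The constants, and the smallness required of $\delta$, depend only on $\eps$ and on the compact set.
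\end{lem}

\begin{proof}
All the $V_k$ lie in a compact set $\mathcal V\subset\X^m$ of tuples whose brackets of length two span. Let $\mathfrak l$ be the Lie algebra generated by a tuple of $\mathcal V$. Let $\mathfrak l^n$ be the span of its brackets of length at least $n$, and $\mathfrak l_x$ the subalgebra of fields vanishing at $x$. We have $\mathfrak l=\mathfrak l_x+\mathfrak l^2$. If $\mathfrak l=\mathfrak l_x+\mathfrak l^n$, then $\mathfrak l^2=[\mathfrak l,\mathfrak l]\subset\mathfrak l_x+\mathfrak l^{n+1}$, and so $\mathfrak l=\mathfrak l_x+\mathfrak l^{n+1}$. Thus every $\mathfrak l^n$ spans.

Fix $n\geq18/\eps$. By compactness there is $n'$ such that the nested brackets of lengths between $n$ and $n'$ span, uniformly on $\mathcal V$. Let $k$ be the first index with $\delta_k\leq\delta^{2/n}$. For small $\delta$ we have $\delta_k\geq\delta^{3/n}$.

For $n\leq l\leq n'$ put $t=\delta^{1/l}$, so that $\delta_k\leq t^2$. We use lemma \ref{lemtaylor} with $\Lambda_r$ independent of $\delta$. By \eqref{prod}, the element $\gamma_{k,i}^{\lfloor t/\delta_k\rfloor}$ has $\Log$ equal to $t(v_{k,i}+O(t))$. By \eqref{comm}, a nested commutator of $l$ such elements has $\Log$ equal to $\delta(y+O(t))$, where $y$ is, up to sign, the corresponding bracket of the $v_{k,i}$. Its length is at most $C\delta_k^{-6}\leq C\delta^{-18/n}$. These commutators are the required words.
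\end{proof}

\subsection{Proof of theorem \ref{thm2}}

Let $f\in U$, and let $(w_1,\dots,w_m)$ be the limit of $V_k$. This tuple spans. By \eqref{euler}, $\gamma_{k,i}^{\lfloor t/\delta_k\rfloor}\to e^{tw_i}$ in $\Diff(M)$ for $|t|\leq1$. Hence $w_i\in\Lie(\Gamma)$, and $\Gamma$ is ample.

The closure of an ample group is transitive, so its orbits are dense. A bounded measurable function, or a probability, which is invariant under the group is invariant under its closure. It is then killed by the Lie derivatives along a spanning family of fields. The function is therefore constant. The probability has a smooth density by ellipticity, and this density has no zero by transitivity. The ratio of two invariant densities is constant. This proves i), for any ample group.

For ii), let $x,x'$ be at a small distance $\varrho$. Apply lemma \ref{lemshort} at the scale $\theta\varrho$, where $\theta$ is a small constant. Write $\exp_x^{-1}x'=\sum t_iy_i(x)$ with $|t_i|\leq C\varrho$. By \eqref{prod}, the word $\prod_i\kappa_i^{\lfloor t_i/(\theta\varrho)\rfloor}$ sends $x$ within $C(\theta\varrho+\varrho^2)\leq\varrho/2$ of $x'$. Its length is at most $C\varrho^{-\eps}$. We repeat this until the distance is at most $\delta$, and the total length is at most $C\delta^{-\eps}$. Finally, by density of the orbits and compactness, words of bounded length bring any point within a given small distance of any other.\hfill$\square$

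\subsection{Proof of theorem \ref{thm1}}

Let $G$ be the closure of the group generated by the flows of the $X_j$. It is ample by H\"ormander's condition, and by \eqref{C} it preserves no nonzero closed $1$-form. Let $U$ be given by proposition \ref{propmain}, and choose in $U$ a tuple of finite products of flows $e^{tX_j}$.

Replace each factor $e^{tX_j}$ by $(e^{h_jX_j})^{\lfloor t/h_j\rfloor}$. If $h_0$ is small and all $h_j\leq h_0$, we obtain a tuple $f$ which stays in a fixed compact subset of $U$. Let $\mathcal D(u)$ be the sum in the right side of \eqref{poinc}. All our maps preserve $\mu$, so for any word $\kappa$ in the $f_a^{\pm1}$,
\begin{equation}\label{word}
\|u\circ\kappa-u\|_{L^2}\leq C\operatorname{length}(\kappa)\,\mathcal D(u).
\end{equation}

Let us prove i). We may assume $s<1$ and $\bar u=0$. Choose $\eps>0$ with $(1+\eps)^2<1+s$. Let $\psi$ be smooth, with $\bar\psi=0$ and $\|\psi\|_{H^s}\leq1$. Solving a Laplace equation, write $\psi=\dive F$ with $\|F\|_{H^{1+s}}\leq C$, the divergence being that of $\mu$. Take a dyadic decomposition
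$$F=\sum_{\lambda\in2^{\mathbb N}}F_\lambda,\qquad\|F_\lambda\|_{H^l}\leq C_l\lambda^{l-1-s}.$$
For each $\lambda$, apply lemma \ref{lemshort} with $\delta=\theta\lambda^{-1-\eps}$, where $\theta$ is small. The bounds of that lemma let us write $F_\lambda=\sum_i\varphi_iy_i$ with $\|\varphi_i\|_{H^l}\leq C_l\lambda^{l-1-s}$.

Apply Taylor's formula on $[0,\delta]$ to $t\mapsto\Exp(ty_i)^*(\varphi_i\mu)$. Since $\kappa_i=\Exp(\delta y_i)$ preserves $\mu$, we get
$$\dive(\varphi_iy_i)=\delta^{-1}(\varphi_i\circ\kappa_i-\varphi_i)+e_i,\qquad\|e_i\|_{H^l}\leq C\delta\lambda^{l+1-s}\quad(l=0,1).$$
Hence $\|e_i\|_{H^s}\leq C\delta\lambda=C\theta\lambda^{-\eps}$. By \eqref{word},
$$\Big|\int u\,\dive F_\lambda\,d\mu\Big|\leq C\delta^{-1-\eps}\lambda^{-1-s}\mathcal D(u)+C\theta\lambda^{-\eps}\|u\|_{H^{-s}}.$$
By the choice of $\eps$, both terms are summable in $\lambda$. Taking the supremum over $\psi$,
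$$\|u\|_{H^{-s}}\leq C\theta^{-1-\eps}\mathcal D(u)+C\theta\|u\|_{H^{-s}},$$
with $C$ independent of $\theta$ and of the $h_j$. For $\theta$ small, this is \eqref{poinc}.

Let us prove ii). By convexity,
\begin{align*}
\|u\|_{L^2}^2-\|T_hu\|_{L^2}^2&\geq\frac1p\sum_j\big(\|u\|_{L^2}^2-\|T_{j,h}u\|_{L^2}^2\big)\\
&=\frac1{2p}\sum_j\iint\|u\circ e^{|t-t'|hX_j}-u\|_{L^2}^2\,d\nu(t)d\nu(t').
\end{align*}
Choose $0<a<b$ such that the event $a\leq|t-t'|\leq b$ has positive probability, and put $h_\nu=h_0/b$. Let $h_j\in[ah,bh]$ minimize $\|u\circ e^{h_jX_j}-u\|_{L^2}$. Since $T_h$ is self-adjoint, \eqref{poinc} gives
\begin{equation}\label{dir}
h^2\|u-\bar u\|_{H^{-s}}^2\leq C\langle(1-T_h^2)u,u\rangle .
\end{equation}
Now let $\bar f=0$. Put $u=\sum_{n<N}T_h^{2n}f$ and $\Sigma=\sum_{n<N}\|T_h^nf\|_{L^2}^2=\langle f,u\rangle$. Then
$$\langle(1-T_h^2)u,u\rangle=\langle f-T_h^{2N}f,u\rangle\leq\Sigma .$$
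By \eqref{dir}, $\Sigma^2\leq C\|f\|_{H^s}^2\|u\|_{H^{-s}}^2\leq Ch^{-2}\|f\|_{H^s}^2\Sigma$, and \eqref{mix} follows. The terms of the series are nonincreasing, which gives the rate. By \eqref{dir}, the eigenvalue $1$ is simple. The convergence of the series implies $T_h^nf\to\bar f$ almost everywhere, and we apply this to a countable set of smooth functions which is dense in $C^0(M)$.

For the converse, let $\omega\neq0$ be closed with $\omega(X_j)=c_j$ constant. Recall that $\omega$ has no zero. Let $\alpha_1,\dots,\alpha_b$ be closed forms with integer periods whose classes form a basis of $H^1(M,\R)$, and write $[\omega]=\sum a_l[\alpha_l]$. Put $s_0=1/(p+b)$. By Dirichlet's theorem, for infinitely many $n$ all the numbers $na_l$ and $nh_jc_j$ are within $n^{-s_0}$ of integers. If $m_l$ is the integer nearest to $na_l$, the form
$$\omega_n=n\omega+\sum_l(m_l-na_l)\alpha_l$$
has integer periods. So $u_n(x)=\exp(2i\pi\int_{x_0}^x\omega_n)$ is well defined, and $\mathcal D(u_n)\leq Cn^{-s_0}$.

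Since $\omega$ has no zero, an integration by parts gives $\int u_n\,d\mu\to0$. Also $|u_n|=1$ and $\|u_n\|_{H^s}\leq Cn^s$ for $s\leq1$. By duality, $u_n-\int u_n\,d\mu$ has $H^{-s}$ norm at least $n^{-s}/C$ for large $n$. For $s<s_0$, the real or imaginary parts of the $u_n$ contradict \eqref{poinc}.\hfill$\square$

\subsection{Proof of corollary \ref{cor}}

If some words in a tuple form an element of the open set $U$, the same is true for all nearby tuples. The tuple is then stably ample by theorem \ref{thm2}. We have just seen that this applies to the maps $e^{hX_j}$, when \eqref{C} holds and $h\leq h_0$.

It also applies in case ii), with $G$ the closure of the image of $H$. Indeed, the brackets of the generating fields of the action span. So $G$ is ample, and an invariant closed $1$-form, which kills these brackets, is zero.

Finally, suppose that \eqref{C} fails, and keep $\omega$ and $c_j$ as above. Choose a vector field $w$ with $\omega(w)=1$, a closed form $\omega'$ near $\omega$ with rational periods, and numbers $c'_j$ near $c_j$ with $hc'_j$ rational. The fields
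$$X'_j=X_j+\frac{c'_j-\omega'(X_j)}{\omega'(w)}\,w$$
are close to the $X_j$ and satisfy $\omega'(X'_j)=c'_j$. For a suitable integer $n\geq1$, the nonconstant function $\exp(2i\pi n\int_{x_0}^x\omega')$ is well defined and invariant under all the $e^{hX'_j}$.\hfill$\square$

\section{Appendix}

\begin{lem}\label{lemS}
Let $V\in\X^m$ span. There are $\rho_0,\tau_0>0$ such that for $Y\in\X^m$ with $\|Y-V\|_2\leq\rho_0$, and $\tau\in\,]0,\tau_0]$, the operator $S=S_{Y,\tau}$ has a smooth kernel and satisfies
$$\|S\|_{0\to0}\leq1+C\tau,\qquad\|S-1\|_{1\to0}\leq C\tau,$$
$$\|Su\|_r\leq C_r\Big(\frac{1+\|Y\|_{r+2}}\tau\Big)^{C_r}\|u\|_{L^2}.$$
\end{lem}

\begin{proof}
Let $\Psi_t$ be the inverse of $e^{t_1y_1}\cdots e^{t_my_m}$. Then
$$Su(x)=\int\tau^{-m}\chi(t/\tau)\,(d\Psi_t(x))^{-1}u(\Psi_t(x))\,dt .$$
The $C^1$ distance from $\Psi_t$ to the identity is at most $C|t|$, which gives the first two bounds. For $|t|\leq1$, the map $(t,x)\mapsto\Psi_t(x)$ is uniformly bounded in $C^2$, and its $C^l$ norm is bounded by a polynomial in $\|Y\|_l$. Moreover $\partial_{t_i}\Psi_t(x)=-y_i(x)$ at $t=0$.

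Near a given point, $d$ of the $y_i$ are uniformly independent. For $|t|\leq\tau_0$ we can therefore replace the corresponding $d$ variables $t_i$ by $x'=\Psi_t(x)$, and the Jacobian is bounded below. Integrating over the other $m-d$ variables gives a smooth kernel in $(x,x')$. Its derivatives of order $r$ are bounded by a polynomial in $\tau^{-1}$ and $\|Y\|_{r+2}$.
\end{proof}

The two results below were used in the proof of lemma \ref{lemspec}. The first is Chernoff's product formula \cite[III.5.3]{EN}. The second is a completeness theorem of Keldysh type \cite[XI.9.31]{DS}.

\begin{thm}\label{chernoff}
Let $F(t)$, $t\geq0$, be operators on a Banach space with $F(0)=1$ and $\|F(t)\|\leq e^{wt}$. Assume that $(F(t)u-u)/t\to-\Delta u$ as $t\to0$, for $u$ in a dense subspace $\mathcal E$, and that $(\lambda+\Delta)\mathcal E$ is dense for some $\lambda>w$. Then the closure of $-\Delta|_{\mathcal E}$ generates a strongly continuous semigroup, and $F(t/l)^l\to e^{-t\Delta}$ strongly as $l\to\infty$.
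\end{thm}

\begin{thm}\label{keldysh}
Let $\Delta$ be a densely defined operator on a Hilbert space, whose resolvent at some point lies in the Schatten class of exponent $b<\infty$. Assume that finitely many rays from $0$ cut the plane into sectors of angle less than $\pi/b$, and that far out on each ray the resolvent exists and has at most polynomial growth. Then the generalized eigenvectors of $\Delta$ span a dense subspace.
\end{thm}

\end{document}
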